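# Scattering for the radial defocusing cubic Schrödinger equation on $\mathbb R^3$ in the critical space $\dot H^{1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every radial datum in $\dot H^{1/2}(\mathbb R^3)$ generates a global, scattering solution of the defocusing cubic Schrödinger equation. No a priori bound on the critical norm is assumed. The main new tool is a monotonicity formula at the level of $3/2$ derivatives, built from a conservation law of the integrable one-dimensional equation. It gives spacetime bounds that depend on the energy alone.

## 1. Introduction

We study
$$iu_t+\Delta u=F(u):=|u|^2u,\qquad x\in\mathbb R^3. \tag{1.1}$$
The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the $\dot H^{1/2}$ norm, and the problem is ill-posed below this regularity [3]. No known conservation law controls the critical norm.

**Previous results.** For defocusing equations strictly between the mass-critical and energy-critical powers, the large-data theory in the critical Sobolev space has been conditional. Kenig and Merle [12] proved that a solution of (1.1) scatters *if* it stays bounded in $\dot H^{1/2}$, and posed the problem of proving this bound. Conditional theorems for other powers include those of Murphy [16] and Gao, Miao and Yang [9].

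Unconditional results for (1.1) have required more of the data.

- Scattering in $H^s$ was proved for radial data and $s>5/7$ by Bourgain [1], and for general data and $s>4/5$ by Colliander, Keel, Staffilani, Takaoka and Tao [4].
- The range $s>1/2$ was reached by Dodson [5] for radial data, and recently by Su and Zhao [19] for general data. The endpoint is stated as a conjecture in [19].
- At critical scaling, Dodson proved global existence in a smaller critical space [6], and scattering for radial data in $B^2_{1,1}$ [7]. Shen and Wu [18] treated data in the intersection of $\dot H^{1/2}$ with a subcritical space.

We prove the endpoint conjecture, and hence solve the problem of Kenig and Merle, for radial data.

**Theorem 1.** *For every radial $u_0\in\dot H^{1/2}(\mathbb R^3)$, the solution of (1.1) with datum $u_0$ is global, and there are $u_\pm\in\dot H^{1/2}$ with*
$$\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{\dot H^{1/2}}=0 .$$
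*Moreover, there is a nondecreasing function $C:[0,\infty)\to[0,\infty)$ such that*
$$\|u\|_{L^\infty_t\dot H^{1/2}_x}+\|u\|_{L^5(\mathbb R\times\mathbb R^3)}\le C(\|u_0\|_{\dot H^{1/2}}).$$

To our knowledge, this is the first unconditional scattering theorem for a Schrödinger equation that covers all radial data in a critical space $\dot H^{s_c}$ with $s_c\ne0,1$. The analogue for the cubic wave equation is due to Dodson [8]. Our proof uses both radial symmetry and the cubic power. The nonradial endpoint remains open.

**The method.** As in [7, 8], we write $u=v+w$, where $w$ is small and $v$ has nice data, and we estimate a conformal energy of $v$. The difficulty is that $v$ can absorb energy from the rough wave $w$. The classical Morawetz estimates bound this absorption in terms of the product of mass and energy, which is too large to be useful here.

In Section 3 we prove a higher-order monotonicity formula with the growing weight $|x|^{3/10}$. A radial function of finite energy satisfies $|v|^2\lesssim|x|^{-4/3}$, so at radius $r$ the nonlinearity is perturbative at frequencies above $r^{-1/3}$. Since $3/10<1/3$, truncating at this position-dependent frequency makes the new functional bounded by the energy alone (Section 4). Consequently the pseudoconformal energy of $v$ grows by only a small factor when time doubles (Section 6). This is slower than the self-similar rate, and scattering follows.

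Frequency-truncated Morawetz estimates combined with weighted smoothing estimates appear in [20, 9]. The use of an odd higher conserved density has a parallel in gas dynamics [15].

## 2. Preliminaries

Write $r=|x|$ and $\langle r\rangle=(1+r^2)^{1/2}$. For radial functions, a prime denotes $\partial_r$. Fix a smooth radial nonincreasing $\chi$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Put $P_{\le K}=\chi(-i\nabla/K)$, $P_{>K}=1-P_{\le K}$ and $P_K=P_{\le K}-P_{\le K/2}$. We use the weights
$$\omega=\min(r^{-1/2},r^{-2/3}),\qquad \nu=\min(r,r^{3/4}).$$

If $|h|$ is radial, integration from $r$ to $\infty$ gives
$$r|h|^2\lesssim\|\nabla|h|\|_2^2,\qquad r^2|h|^3\lesssim\|h\|_4^2\|\nabla|h|\|_2,\qquad r^2|h|^2\lesssim\|h\|_2\|\nabla|h|\|_2. \tag{2.1}$$
If $h$ is radial, then
$$|\nabla^2h|^2=|h''|^2+2|h'|^2/r^2. \tag{2.2}$$

Suppose $ih_t+\Delta h=p_1+p_2$ on an interval containing $t_0$. We use the local smoothing estimate (see [17]) and the Kato smoothing estimate [11]:
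$$\|\langle r\rangle^{-5/8}\nabla h\|_{L^2_{t,x}}\lesssim\|h(t_0)\|_{\dot H^{1/2}}+\|\langle r\rangle^{5/8}p_1\|_{L^2_{t,x}}+\|p_2\|_{L^1\dot H^{1/2}}, \tag{2.3}$$
$$\|r^{-1}h\|_{L^2_{t,x}}\lesssim\|h(t_0)\|_2+\|rp_1\|_{L^2_{t,x}}+\|p_2\|_{L^1L^2}. \tag{2.4}$$

If $ih_t+\Delta h=\Theta$ and $\mathbf a=a(r)x/r$, the Morawetz identity reads
$$\frac d{dt}\int a\operatorname{Im}(\bar hh_r)=\int 2a'|h_r|^2+\frac{2a}r|\nabla_{\rm ang}h|^2-\frac12(\Delta\operatorname{div}\mathbf a)|h|^2+\operatorname{Re}\big[\bar\Theta(2ah_r+h\operatorname{div}\mathbf a)\big]. \tag{2.5}$$
We apply (2.3)–(2.5) to vector-valued functions componentwise.

Finally, we use the standard theory of (1.1) [2, 12]. Schwartz data give global Schwartz solutions. Data in $\dot H^{1/2}$ give maximal solutions, which depend continuously on the data in Strichartz norms on compact subintervals of the lifespan. By the Strichartz estimates and
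$$\||\nabla|^{1/2}F(u)\|_{L^{8/5}L^{4/3}}\lesssim\|u\|_{L^8L^4}^2\||\nabla|^{1/2}u\|_{L^{8/3}L^4},$$
a maximal solution with finite $L^8_tL^4_x$ norm is global, lies in $L^5_{t,x}$, and scatters.

## 3. A higher-order monotonicity formula

Fix $\delta=3/10$. For radial $q$ and $\mu>0$ define
$$\mathcal I_\mu[q]=\int_{\mathbb R^3}r^\delta\Big(\operatorname{Im}(\bar q'q'')+\frac32\mu|q|^2\operatorname{Im}(\bar qq')\Big)dx .$$
The expression in parentheses is a conserved density of the one-dimensional cubic equation [21].

**Proposition 2.** *Let $q$ be a radial Schwartz solution of $iq_t+\Delta q=\mu(t)F(q)+\Theta$, with $\frac12\le\mu\le1$. There are absolute constants $c,C>0$ such that*
$$\begin{aligned}\frac d{dt}\mathcal I_\mu[q]\ge{}&c\int r^{\delta-1}\big(|\nabla^2q|^2+|q|^2|\nabla q|^2+|q|^6\big)\\&-C\int r^\delta\Big(|\nabla\Theta|\big(|\nabla^2q|+|q|^3\big)+|\Theta||q|^2|\nabla q|+|\dot\mu||q|^3|\nabla q|\Big).\end{aligned}$$

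*Proof.* The contributions of $\Theta$ and $\dot\mu$ are bounded by the second line. For the term containing $\Theta''$, integrate by parts once and use (2.2). Since $\mathcal I_\mu[q]=\mu^{-1}\mathcal I_1[\sqrt\mu\,q]$, it remains to treat $\mu=1$ and $\Theta=0$.

Take $\mathbf a=r^\delta x/r$. Then
$$\operatorname{div}\mathbf a=(2+\delta)r^{\delta-1},\qquad-\Delta\operatorname{div}\mathbf a=\beta r^{\delta-3},\qquad\beta=\delta(1-\delta)(2+\delta).$$
Because $\delta>0$, no boundary terms arise at the origin below.

Apply (2.5) to $h=\nabla q$, for which $|h_r|=|q''|$ and $|\nabla_{\rm ang}h|^2=2|q'|^2/r^2$. The part of $\frac d{dt}\mathcal I_1$ that is quadratic in $q$ is therefore
$$\int r^{\delta-1}\Big(2\delta|q''|^2+\big(4+\tfrac\beta2\big)\frac{|q'|^2}{r^2}\Big)dx. \tag{3.1}$$

Put $\rho=|q|^2$ and $j=\operatorname{Im}(\bar qq')$. The equation gives
$$\rho_t=-2j'-\frac4rj,\qquad j_t=-2(|q'|^2)'-\frac4r|q'|^2+\frac12(\Delta\rho)'-\rho\rho'.$$
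The nonlinear contribution to $\partial_t\operatorname{Im}(\bar q'q'')$ is
$$\rho'\operatorname{Re}(\bar qq'')-\tfrac12\rho'\rho''-2\rho'|q'|^2=-3\rho'|q'|^2 .$$
Adding $\frac32(\rho j)_t$, we find that the rest of $\frac d{dt}\mathcal I_1$ is the integral against $r^\delta dx$ of
$$-\Big(3\rho|q'|^2+\frac32j^2+\frac12\rho^3\Big)'-\frac6r\big(j^2+\rho|q'|^2\big)+\frac34\rho(\Delta\rho)' .$$

Integration by parts gives $-\int r^\delta h'\,dx=(2+\delta)\int r^{\delta-1}h\,dx$ and
$$\int r^\delta\rho(\Delta\rho)'dx=\int r^{\delta-1}\Big(\big(1+\tfrac32\delta\big)\rho'^2+\frac\beta2\frac{\rho^2}{r^2}\Big)dx.$$
Since $j^2=\rho|q'|^2-\rho'^2/4$, the rest of $\frac d{dt}\mathcal I_1$ equals
$$\int r^{\delta-1}\Big(-\big(3-\tfrac92\delta\big)\rho|q'|^2+\big(\tfrac32+\tfrac34\delta\big)\rho'^2+\big(1+\tfrac\delta2\big)\rho^3+\frac{3\beta}8\frac{\rho^2}{r^2}\Big)dx. \tag{3.2}$$

The first term is negative. To handle it, use $\rho|q'|^2=\frac14(\rho^2)''-\frac12\rho'^2-\rho\operatorname{Re}(\bar qq'')$, which gives
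$$\int r^{\delta-1}\rho|q'|^2dx=\int r^{\delta-1}\Big(\frac{\delta(1+\delta)}4\frac{\rho^2}{r^2}-\frac12\rho'^2-\rho\operatorname{Re}(\bar qq'')\Big)dx. \tag{3.3}$$
Combining (3.1)–(3.3),
$$\begin{aligned}\frac d{dt}\mathcal I_1=\int r^{\delta-1}\Big(&2\delta|q''|^2+\big(3-\tfrac92\delta\big)\rho\operatorname{Re}(\bar qq'')+\big(1+\tfrac\delta2\big)\rho^3\\&+\big(4+\tfrac\beta2\big)\frac{|q'|^2}{r^2}+\big(3-\tfrac32\delta\big)\rho'^2+\frac34\delta^3\frac{\rho^2}{r^2}\Big)dx .\end{aligned}$$

For $\delta=3/10$, the first three terms are at least
$$0.6\,|q''|^2-1.65\,|q''||q|^3+1.15\,|q|^6 .$$
This form is positive definite, because $1.65^2=2.7225<2.76=4(0.6)(1.15)$. The other three coefficients are positive. By (2.2) we therefore control $|\nabla^2q|^2+|q|^6$, and (3.3) then controls $|q|^2|\nabla q|^2$. ∎

## 4. An energy estimate independent of mass and time

For functions on $I\times\mathbb R^3$ set
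$$\mathcal F(f,g)=\|\langle r\rangle^{3/4}f\|_{L^2_{t,x}}+\|\nu\nabla f\|_{L^2_{t,x}}+\|\nabla g\|_{L^1L^2}+\|g\|_{L^1L^4}.$$

**Theorem 3.** *There are absolute constants $\eta,C>0$ with the following property. Let $I=[t_0,t_1]$, and let $\mu:I\to[\frac12,1]$ be smooth and nonincreasing. Let $Y,f,g$ be smooth in time, radial and Schwartz in space, with*
$$iY_t+\Delta Y=\mu F(Y)+f+g .$$
*Suppose that $E(t):=\frac12\|\nabla Y\|_2^2+\frac\mu4\|Y\|_4^4\le\eta^3$ on $I$, and that $\mathcal F(f,g)\le1$. Then*
$$E(t_1)\le E(t_0)+C\mathcal F(f,g).$$

*Proof.* Implicit constants in this proof are independent of $I$ and of $\eta\le1$. By (2.1), $|Y|\lesssim\eta\omega$.

**Step 1: smoothing at scale $r^{1/3}$.** Choose a real radial $\varphi\in C_c^\infty(\{r<10^{-3}\})$ with $\int\varphi=1$ and $\int r^2\varphi=0$. The vector field
$$k(x)=\frac{x}{4\pi|x|^3}\int_{|y|>|x|}\varphi(y)\,dy$$
is integrable and supported in the same ball. Its divergence is the Dirac mass minus $\varphi$. Its moments of orders zero and one vanish, by symmetry and because $\int x\cdot k=\frac12\int r^2\varphi=0$.

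Let $R$ range over $1,2,4,\dots$, and put $\ell_R=R^{1/3}$ and $\ell=\langle r\rangle^{1/3}$. Let $S_R$ and $V_R$ be convolution with $\ell_R^{-3}\varphi(\cdot/\ell_R)$ and $\ell_R^{-3}k(\cdot/\ell_R)$. Then
$$1-S_R=\ell_R\operatorname{div}V_R. \tag{4.1}$$
Let $U_R$ denote either $1-S_R$ or $V_R$. For any set $A$, with $A^+$ its $10^{-3}\ell_R$-neighbourhood, Taylor's formula gives
$$\|U_Rh\|_{L^2(A)}\lesssim\ell_R^n\|\nabla^nh\|_{L^2(A^+)},\qquad n=0,1,2. \tag{4.2}$$

Put $\chi_1=\chi$ and $\chi_R=\chi(x/R)-\chi(2x/R)$ for $R\ge2$. Define $Q=\sum_R\chi_RS_R$. For any fixed power $W$ of $\langle r\rangle$,
$$\begin{aligned}\|WQh\|_p+\|W\ell\nabla Qh\|_p&\lesssim\|Wh\|_p,\\ \|\nabla Qh\|_2+\|\ell\nabla^2Qh\|_2&\lesssim\|\nabla h\|_2,\\ \|W(1-Q)h\|_2+\|W\ell\nabla(1-Q)h\|_2&\lesssim\|W\ell^2\nabla^2h\|_2.\end{aligned} \tag{4.3}$$
These follow from Young's inequality and (4.2) on each annulus. In the second line, when all derivatives fall on $\chi_R$, use $\sum\nabla\chi_R=0$ to replace $S_R$ by $S_R-1$.

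Set
$$\Phi=QY,\qquad H_R=(1-S_R)Y,\qquad H=Y-\Phi=\sum\chi_RH_R,\qquad G=F(Y)-F(\Phi).$$
By (4.3) and the local integrability of $\omega$,
$$|\Phi|+\ell|\nabla\Phi|\lesssim\eta\ell^{-2},\qquad\|\nabla\Phi\|_2+\|\ell\nabla^2\Phi\|_2+\|\Phi\|_4\lesssim1. \tag{4.4}$$

Write $\|h\|_*=\|\langle r\rangle^{-7/20}h\|_{L^2(I\times\mathbb R^3)}$ and $A_R=\{R/8\le\langle r\rangle\le8R\}$. Define
$$M=\big\||\nabla^2\Phi|+|\Phi||\nabla\Phi|+|\Phi|^3\big\|_*,\qquad B_R=R^{-7/20}\big\|\ell_R^{-1}|\nabla H_R|+\ell_R^{-2}|H_R|\big\|_{L^2(I\times A_R)},$$
and let $B^2=\sum B_R^2$ and $X=M+B$. The quantity $X$ is finite. In Steps 2–4 we show that $X\lesssim1$.

**Step 2: the nonlinearity.** Put
$$D=|\nabla^2\Phi|+\ell^{-1}|\nabla H|+\ell^{-2}|H|,\qquad N=\ell^4|\nabla^2F(\Phi)|+\ell^3\min(r,1)|\nabla G|+\ell^2|G|.$$
We claim that
$$\|D\|_*\lesssim X,\qquad\|N\|_*\lesssim\eta^2X. \tag{4.5}$$
The first bound follows from the definitions. For the second, (4.4) gives
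$$|G|\lesssim\eta^2\omega^2|H|,\qquad|\nabla G|\lesssim\eta^2\omega^2\big(|\nabla H|+\ell^{-1}|H|\big).$$
For $r\ge1$ we have $\omega^2\sim\ell^{-4}$. For $r\le1$ we have $\omega^2=1/r$, and we apply Hardy's inequality to $\chi H$. This bounds the terms containing $G$.

Next,
$$\ell^4|\nabla^2F(\Phi)|\lesssim\eta^2|\nabla^2\Phi|+\eta\ell^2|\nabla\Phi|^2.$$
With $W=\ell^4\langle r\rangle^{-7/10}$, an integration by parts and (2.2) give
$$\int W|\nabla\Phi|^4\lesssim\int W|\Phi||\nabla\Phi|^2|\nabla^2\Phi|.$$
By (4.4) and Cauchy–Schwarz, $\|\ell^2|\nabla\Phi|^2\|_*\lesssim\eta M$. This proves (4.5).

**Step 3: the rough part.** The function $h=U_RY$ solves $ih_t+\Delta h=p_1+p_2$, where $p_1=U_R(\mu F(Y)+f)$ and $p_2=U_Rg$. By (4.2),
$$\|h\|_{L^\infty L^2}+\|p_2\|_{L^1L^2}\lesssim\ell_R,\qquad\|\nabla h\|_{L^\infty L^2}+\|\nabla p_2\|_{L^1L^2}\lesssim1. \tag{4.6}$$

Let $R_*\ge128$ be a constant to be chosen, and suppose first that $R\ge R_*$. Take a smooth nondecreasing $\theta$ that vanishes on $[0,\frac1{32}]$ and equals $1$ on $[\frac1{20},\infty)$. Use (2.5) with
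$$a(r)=\int_0^{r/R}\theta(s)s^{-5/4}ds .$$
This weight is bounded and supported in $r\ge R/32$. It satisfies $a',\,a/r\gtrsim R^{-1}$ on $A_R$, and
$$a^2\lesssim(r/R)^{1/4}ra',\qquad|\operatorname{div}\mathbf a|\lesssim r^{-1},\qquad|\Delta\operatorname{div}\mathbf a|\lesssim r^{-3}.$$
The boundary terms in time and the terms containing $p_2$ are $O(\ell_R)$, by (4.6) and Hardy's inequality. Applying Cauchy–Schwarz to the terms containing $p_1$, we obtain
$$R^{-1}\|\nabla h\|^2_{L^2(I\times A_R)}\lesssim\ell_R+\iint_{r\ge R/32}\Big((r/R)^{1/4}r|p_1|^2+r^{-3}|h|^2\Big).$$

The contribution of $f$ to the right side is $O(1)$. For the remaining terms, apply (4.2) with $n=2$ to $\Phi$ and $F(\Phi)$, and with $n=1$ to $H$ and $G$. On $r\ge R/64$ we have $\ell_R\lesssim\ell$, so
$$\ell_R^2|\nabla^2F(\Phi)|+\ell_R|\nabla G|\lesssim\ell_Rr^{-1}N,\qquad\ell_R^2|\nabla^2\Phi|+\ell_R|\nabla H|\lesssim\ell_Rr^{1/3}D.$$
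Using both choices of $U_R$, together with (4.1), we get
$$B_R^2\lesssim R^{\frac3{10}-\frac13}+R^{\frac3{10}}\iint_{r\ge R/64}\Big((r/R)^{1/4}r^{-1}N^2+r^{-7/3}D^2\Big).$$
Since $\frac14<\frac3{10}<\frac13$, we can sum in $R$:
$$\sum_{R\ge R_*}B_R^2\lesssim1+\|N\|_*^2+R_*^{-4/3}\|D\|_*^2 .$$

Now suppose $R<R_*$. Split $F(Y)=F(\Phi)+(1-\chi)G+\chi G$, and apply (4.2) with $n=2,1,0$ respectively. Since $\frac58-1<-\frac7{20}$,
$$\|\langle r\rangle^{5/8}p_1\|_{L^2_{t,x}}\le C(R)(1+\|N\|_*). \tag{4.7}$$
Thus (2.3), (4.1) and (4.6) give $B_R\le C(R)(1+\|N\|_*)$. Combining the two ranges with (4.5),
$$B\le C(R_*)(1+\eta^2X)+CR_*^{-2/3}X. \tag{4.8}$$

**Step 4: the smooth part.** We have $i\Phi_t+\Delta\Phi=\mu F(\Phi)+\mathcal R+Qg$, where
$$\mathcal R=\mu QG-\mu(1-Q)F(\Phi)+Qf+[\Delta,Q]Y .$$
We claim that
$$\big\|\ell^3|\nabla\mathcal R|+\ell^2|\mathcal R|\big\|_*\lesssim1+\eta^2X+B. \tag{4.9}$$
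For the first three terms of $\mathcal R$, this follows from (4.3) and (4.5). For the last, summation by parts gives
$$[\Delta,Q]Y=\sum_R[\Delta,\chi(x/R)](S_R-S_{2R})Y=\sum_R[\Delta,\chi(x/R)]\big(S_RH_{2R}-S_{2R}H_R\big).$$
The $R$th term is supported in $R\le r\le2R$. Its $L^2_{t,x}$ norm is $\lesssim R^{-1}\ell_RR^{7/20}(B_R+B_{2R})$. A further derivative costs at most $\ell_R^{-1}$, since it can be placed on the cutoff or the mollifier. As $\ell_R^3=R$, this proves (4.9).

Apply Proposition 2 to $\Phi$ and integrate over $I$. Since $r^\delta\le\ell$, (4.3) and (4.4) show that $\mathcal I_\mu[\Phi]$ is $O(1)$, as are the total contributions of $Qg$ and $\dot\mu$. Since $r^\delta\le\ell^3\langle r\rangle^{-7/10}$ and $|\Phi|\lesssim\ell^{-1}$, the contribution of $\mathcal R$ is at most a constant times $M$ times the left side of (4.9). Therefore $M^2\lesssim1+M(1+\eta^2X+B)$, and so
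$$M\lesssim1+\eta^2X+B .$$
Combine this with (4.8). Choosing first $R_*$ large and then $\eta$ small gives $X\lesssim1$.

**Step 5: the origin.** We show that
$$\|\nu^{-1}\nabla H\|_{L^2_{t,x}}\lesssim1. \tag{4.10}$$
On $r\ge1$ this follows from (4.5), because $\frac13+\frac7{20}<\frac34$.

On $r\le1$ we have $H=H_1$, and $H_1$ solves the equation of Step 3 with $U_R=1-S_1$. Besides (4.7), the forcing satisfies
$$\|\min(r,r^{5/8})\nabla p_1\|_{L^2_{t,x}}\lesssim1 .$$
Indeed, for $(1-S_1)\nabla F(\Phi)$ use (4.2) with $n=1$. For $\nabla(\mu G+f)$ use (4.5) and $\mathcal F\le1$. For $\nabla S_1(\mu G+f)$, split the input using $\chi$, and put the derivative on the mollifier in the piece near the origin.

Write $H_1=h_1+h_2$, where $h_2$ has zero initial datum and forcing $(1-\chi)p_1$. Then (2.4) applied to $\nabla h_1$, and (2.3) applied to $\nabla h_2$, give
$$\|r^{-1}\nabla h_1\|_{L^2_{t,x}}+\|\langle r\rangle^{-5/8}\nabla^2h_2\|_{L^2_{t,x}}\lesssim1.$$
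By (2.2), this proves (4.10).

**Step 6: the energy.** Since $\dot\mu\le0$, we have $\dot E\le|\langle-\Delta Y+\mu F(Y),f+g\rangle|$. Hence
$$\begin{aligned}E(t_1)-E(t_0)\le{}&\iint\Big(|\nabla f||\nabla H|+|f|\big(|\Delta\Phi|+|\Phi|^3+|G|\big)\Big)\\&+\int\Big(\|\nabla Y\|_2\|\nabla g\|_2+\|Y\|_4^3\|g\|_4\Big)dt .\end{aligned}$$
By $X\lesssim1$, (4.5) and (4.10), the right side is $\lesssim\mathcal F(f,g)$. ∎

## 5. Small radial solutions

**Lemma 4.** *Let $\phi$ be radial and $w=e^{it\Delta}\phi$. Then*
$$\|w\|_{L^8L^4}+\|w\|_{L^2L^\infty}+\sup_r\|rw_r\|_{L^2_t}+\Big(\int_0^\infty r\sup_t|w|^2dr\Big)^{1/2}\lesssim\|\phi\|_{\dot H^{1/2}},$$
$$\sup_r\|rw\|_{L^2_t}\lesssim\|\phi\|_{\dot H^{-1/2}},\qquad\|rw\|_{L^4L^\infty}\lesssim\|\phi\|_2 .$$

*Proof.* The $L^8L^4$ bound is a Strichartz estimate. The odd extension $\psi$ of $rw$ solves the free equation on $\mathbb R$, with the same Sobolev norms up to a constant. The one-dimensional estimates [13] are
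$$\|\psi\|_{L^\infty_rL^2_t}\lesssim\|\psi(0)\|_{\dot H^{-1/2}},\qquad\|\psi\|_{L^4_tL^\infty_r}\lesssim\|\psi(0)\|_2,\qquad\|\psi\|_{L^4_rL^\infty_t}\lesssim\|\psi(0)\|_{\dot H^{1/4}}.$$
The first two give the second line of the lemma. The first also bounds $rw_r=\psi_r-\psi/r$, because $\psi/r$ is an average of $\psi_r$.

Let $K,R\in2^{\mathbb Z}$ and $c_K=\|P_K\phi\|_{\dot H^{1/2}}$. Bernstein's inequality and the third estimate give
$$\Big(\int_R^{2R}r\sup_t|P_Kw|^2dr\Big)^{1/2}\lesssim\min\big(KR,(KR)^{-1/4}\big)c_K .$$
Sum in $K$ and take the $\ell^2$ norm in $R$ to obtain the maximal estimate.

The radial $L^2L^\infty$ bound is known [10]; here is a short proof. For $R\le r\le2R$, write
$$w(t,r)=P_{\le1/R}w(t,0)+\sum_{KR\le1}\big(P_Kw(t,r)-P_Kw(t,0)\big)+\sum_{KR>1}P_Kw(t,r).$$
The first term is obtained from $w(\cdot,0)=\psi_r(\cdot,0)\in L^2_t$ by a smooth cutoff in time frequency. It is therefore dominated by the Hardy–Littlewood maximal function of $w(\cdot,0)$, uniformly in $R$. In $L^2_tL^\infty(R\le r\le2R)$, the terms of the first sum are $O(KRc_K)$, by the endpoint Strichartz and Bernstein inequalities. Those of the second sum are $O((KR)^{-1/2}c_K)$, by the one-dimensional Sobolev inequality and the $L^\infty_rL^2_t$ bounds. Sum as before. ∎

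Call a radial Schwartz solution $w$ of (1.1) *$\varepsilon$-small* if
$$\|w\|_{L^\infty\dot H^{1/2}}+\|F(w)\|_{L^1\dot H^{1/2}}\le\varepsilon .$$
This notion is scale invariant. Since $\|F(w)\|_{\dot H^{1/2}}\lesssim\|w\|_\infty^2\|w\|_{\dot H^{1/2}}$, Lemma 4 and a continuity argument show that radial Schwartz data of sufficiently small $\dot H^{1/2}$ norm generate $\varepsilon$-small solutions.

By Duhamel's formula and Minkowski's inequality, an $\varepsilon$-small solution obeys the first line of Lemma 4 with right side $\varepsilon$. Its high-frequency part $z=P_{>1}w$ obeys both lines with right side $\varepsilon$. It follows that
$$\|\langle r\rangle^{-7/12}(|z|+|\nabla z|)\|_{L^2_{t,x}}+\|\langle r\rangle^{1/12}z\|_{L^2L^\infty}+\|z\|_{L^\infty L^2}+\|rz\|_{L^4L^\infty}\lesssim\varepsilon, \tag{5.1}$$
$$\|r^{1/2}z\nabla z\|_{L^2_{t,x}}+\|r|z|^2\|_{L^2L^\infty}\lesssim\varepsilon^2. \tag{5.2}$$
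For the second norm in (5.1), use $r^{1/6}|z|^2\le2\int_1^\infty s^{1/6}|z||z_s|\,ds$ when $r\ge1$. The first norm in (5.2) is bounded by the maximal norm times $\sup_r\|rz_r\|_{L^2_t}$. The second follows from the first, since $r|z|^2\lesssim(\int_r^\infty s^3|z|^2|z_s|^2ds)^{1/2}$.

## 6. Doubling the time

For $t>0$ define
$$\mathcal J=\nabla-\frac{ix}{2t},\qquad\mathcal E[v](t)=t^2\Big(\frac12\|\mathcal Jv\|_2^2+\frac14\|v\|_4^4\Big).$$
Thus $\mathcal E$ is the pseudoconformal energy. We have $|\nabla|v||\le|\mathcal Jv|$, and
$$\mathcal J(h_1\bar h_2h_3)=(\mathcal Jh_1)\bar h_2h_3+h_1\overline{\mathcal Jh_2}\,h_3+h_1\bar h_2\,\mathcal Jh_3 .$$

**Proposition 5.** *For each $\kappa\in(0,1]$ there is $\varepsilon>0$ with the following property. Let $u$ be a radial Schwartz solution of (1.1), let $w$ be an $\varepsilon$-small solution, and put $v=u-w$. Suppose that $T>0$, $L\ge\kappa\sqrt T$, and*
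$$\mathcal E[v](T)\le L^3,\qquad\|v(T)\|_2^2\le L .$$
*Then $\mathcal E[v](t)\le(\frac54L)^3$ and $\|v(t)\|_2^2\le\frac54L$ for all $t\in[T,2T]$.*

*Proof.* The statement is invariant under scaling, with $(T,L)\mapsto(\lambda^{-2}T,\lambda^{-1}L)$. We may therefore assume that
$$L^3=\sigma T^2,\qquad\sigma=\min(\kappa^4,\eta^3/3),$$
where $\eta$ is the constant in Theorem 3. Implicit constants may now depend on $\kappa$. The condition $L\ge\kappa\sqrt T$ gives $1\le L\le T\sim L^{3/2}$. All times below lie in $[T,2T]$.

**Step 1: a phase-space decomposition of $w$.** Let $K_0\le1$ be the smallest power of $2$ that is at least $L/T$. For dyadic $K_0<K\le1$ put $\tilde P_K=P_K$, and put $\tilde P_{K_0}=P_{\le K_0}$. Note that $(KT)^{-1}\lesssim K$ for $K\ge K_0$. Define
$$\Pi=\sum_{K_0\le K\le1}\chi\Big(\frac x{KT}\Big)\tilde P_K,\qquad b=\Pi w,\qquad d=P_{\le1}w-b,\qquad z=P_{>1}w .$$
Thus $w=b+d+z$. We will add $b$ to $v$, and treat the distant part $d$ and the high-frequency part $z$ as forcing.

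We claim that
$$\|\mathcal J\Pi\phi\|_2+\|\Pi\phi\|_4+L^{-1/2}\|\Pi\phi\|_2\lesssim\|\phi\|_{\dot H^{1/2}},\qquad\|\Pi\phi\|_\infty\lesssim\|\phi\|_\infty, \tag{6.1}$$
$$\|\mathcal J[\Delta,\Pi]\phi\|_2+\|[\Delta,\Pi]\phi\|_4\lesssim T^{-1}\|\phi\|_{\dot H^{1/2}}. \tag{6.2}$$

Normalize $\|\phi\|_{\dot H^{1/2}}=1$, and put $m_K=\|\tilde P_K\phi\|_{L^2(r\le2KT)}$. Then $m_K\lesssim K^{-1/2}$ for $K>K_0$. Also $m_{K_0}\lesssim L^{1/2}$, by Hölder's inequality and $\dot H^{1/2}\subset L^3$. The $K$th term of $\Pi\phi$ has $L^4$ norm $O(K^{1/4})$, and $\mathcal J$ of it has $L^2$ norm $O(K^{1/2}+Km_K)$. Since $K_0L^{1/2}\lesssim1$, summation gives the first part of (6.1). The second part follows by summation by parts, because $\chi(x/KT)$ is monotone in $K$.

The $K$th term of $T[\Delta,\Pi]\phi$ is
$$2(\nabla\chi)\Big(\frac x{KT}\Big)\cdot K^{-1}\nabla\tilde P_K\phi+\frac1{K^2T}(\Delta\chi)\Big(\frac x{KT}\Big)\tilde P_K\phi,$$
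so the same argument proves (6.2).

By Bernstein's inequality and (2.1),
$$|P_Kw|+K^{-1}|\nabla P_Kw|\lesssim\varepsilon\min(K,r^{-1})\le\varepsilon K^{1/4}r^{-3/4}.$$
The $K$th term of $d$ is supported where $K\le r/T$. Hence
$$d=0\ \text{ for }r\le L,\qquad|d|\lesssim\varepsilon r^{-3/4},\qquad|\mathcal Jd|\lesssim\varepsilon\frac rT\,r^{-3/4}. \tag{6.3}$$

**Step 2: the bootstrap and the mass.** Put $y=v+b$. By (6.1), $|\mathcal E[y]-\mathcal E[v]|\lesssim\varepsilon L^3$ whenever either energy is $O(L^3)$. In particular, $\mathcal E[y](T)\le(1+C\varepsilon)L^3$. Work on an interval $[T,T']\subset[T,2T]$ on which $\mathcal E[y]\le3L^3$. There $\|v\|_4\lesssim1$, so $\int_T^{T'}\|u\|_4^2\,dt\lesssim T$.

The function $h=u-P_{\le1/L}w=v+P_{>1/L}w$ solves
$$ih_t+\Delta h-|u|^2h=|u|^2P_{\le1/L}w-P_{\le1/L}F(w).$$
The potential $|u|^2$ is real. By Bernstein's inequality, the right side has $L^1L^2$ norm $\lesssim\varepsilon T/L+\varepsilon^3TL^{-3/2}\lesssim\varepsilon L^{1/2}$. Also $\|P_{>1/L}w\|_2\lesssim\varepsilon L^{1/2}$. Therefore
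$$\|v(t)\|_2\le(1+C\varepsilon)L^{1/2}. \tag{6.4}$$
Using (2.1) and (6.1), we conclude that both $a=y$ and $a=b$ satisfy
$$\|\mathcal Ja\|_2+\|a\|_4\lesssim1,\qquad\|a\|_2\lesssim L^{1/2},\qquad|a|\lesssim\min(\omega,L^{1/4}r^{-1}). \tag{6.5}$$

**Step 3: the forcing.** Write $\Gamma(a,h)=F(a+h)-F(a)-F(h)$. Since $u=y+d+z$ and $w=b+d+z$, we have
$$iy_t+\Delta y=F(y)+f+g,$$
where
$$g=\Pi F(w)+[\Delta,\Pi]w-F(b)+\Gamma(y,d)-\Gamma(b,d),$$
$$f=f_y-f_b,\qquad f_a=\Gamma(a,d+z)-\Gamma(a,d).$$
We claim that
$$\|\langle r\rangle^{3/4}f\|_{L^2_{t,x}}+\|\nu\mathcal Jf\|_{L^2_{t,x}}+\|\mathcal Jg\|_{L^1L^2}+\|g\|_{L^1L^4}\lesssim\varepsilon. \tag{6.6}$$

The first three terms of $g$ are controlled by (6.1), (6.2) and $\|b\|_{L^2L^\infty}\lesssim\varepsilon$. On the support of $d$ we have $r\ge L$ and $|a|\lesssim r^{-3/4}$. Thus (6.3) gives
$$|\Gamma(a,d)|\lesssim\frac\varepsilon T|a|,\qquad|\mathcal J\Gamma(a,d)|\lesssim\frac\varepsilon T\big(|\mathcal Ja|+L^{-1/2}|a|\big).$$
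With (6.5), this proves the bounds on $g$.

Every monomial in $f_a$ contains a factor $a$ and a factor $z$, possibly conjugated. Hence
$$|f_a|\lesssim\omega^2|z|+|a||z|^2. \tag{6.7}$$
By (5.1), $\|\langle r\rangle^{3/4}\omega^2z\|_{L^2_{t,x}}\lesssim\varepsilon$; on $r\le1$ we use the $L^2L^\infty$ bound. By Hardy's inequality, (5.1) and (5.2),
$$\|\langle r\rangle^{3/4}az^2\|_{L^2_{t,x}}\lesssim\|a/r\|_{L^\infty L^2}\|rz^2\|_{L^2L^\infty}+\|\langle r\rangle^{1/12}z\|_{L^2L^\infty}\|z\|_{L^\infty L^2}\lesssim\varepsilon^2 .$$

For the derivative, the product rule and (6.3) give
$$|\mathcal Jf_a|\lesssim\big(\omega|z|+|z|^2\big)|\mathcal Ja|+\big(\omega^2+\omega|z|\big)|\nabla z|+\frac rT|a||z|\big(|a|+|z|+r^{-3/4}\mathbf 1_{r\ge L}\big).$$
We have $\nu\le r$, $\nu\omega=\min(r^{1/2},r^{1/12})$ and $\nu\omega^2\lesssim\langle r\rangle^{-7/12}$. So the first two terms, multiplied by $\nu$, are $O(\varepsilon)$ in $L^2_{t,x}$ by (5.1), (5.2) and (6.5).

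For $r\le T$, the last term is bounded by the right side of (6.7), which has already been estimated. For $r\ge T$, its product with $\nu$ is $\lesssim L^{1/4}T^{-1}(|z|+r|z|^2)$. By (5.1), this has $L^2_{t,x}$ norm $\lesssim\varepsilon L^{1/4}T^{-1/2}\le\varepsilon$. This proves (6.6).

**Step 4: the pseudoconformal transform.** Define $Y$ by
$$y(t,x)=(T/t)^{3/2}e^{i|x|^2/4t}\,Y(s,Tx/t),\qquad s=T-T^2/t .$$
Define $\tilde f,\tilde g$ from $f,g$ in the same way, with the power $7/2$ in place of $3/2$. Then
$$iY_s+\Delta Y=\mu F(Y)+\tilde f+\tilde g,\qquad\mu=T/t=1-s/T\in[\tfrac12,1].$$
The energy of $Y$ in Theorem 3 equals $T^{-2}\mathcal E[y](t)\le3\sigma\le\eta^3$. Since $t\sim T$, (6.6) gives $\mathcal F(\tilde f,\tilde g)\lesssim\varepsilon$. For small $\varepsilon$, Theorem 3 yields
$$\mathcal E[y](t)\le\mathcal E[y](T)+C\varepsilon T^2\le(1+C\varepsilon)L^3 .$$
This improves the bootstrap hypothesis, so we may take $T'=2T$. Then $\mathcal E[v]\le(1+C\varepsilon)L^3$ on $[T,2T]$. Together with (6.4), this proves the proposition. ∎

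## 7. Proof of Theorem 1

**Global existence and scattering.** Let $\kappa$ be a small absolute constant, fixed below, and take $\varepsilon$ from Proposition 5. Choose $\varepsilon_0$ so that radial Schwartz data of $\dot H^{1/2}$ norm less than $\varepsilon_0$ generate $\varepsilon$-small solutions.

Place the initial time at $t=1$. Write $u_0=v_0+w_0$, where $v_0$ is radial and Schwartz and $\|w_0\|_{\dot H^{1/2}}<\varepsilon_0$. Suppose first that $w_0$ is also Schwartz. Let $w$ be its solution, and put $v=u-w$. Define
$$L_0=\max\big(1,\ \mathcal E[v_0](1)^{1/3},\ \|v_0\|_2^2\big),\qquad L_n=\max\big((5/4)^nL_0,\ \kappa2^{n/2}\big).$$
Since $5/4<\sqrt2$, we have $\frac54L_n\le L_{n+1}$, and $L_n=\kappa2^{n/2}$ for all large $n$. By Proposition 5 and induction, $\mathcal E[v]\le L_{n+1}^3$ on $[2^n,2^{n+1}]$. Hence there is $T_*$, depending only on $v_0$, such that
$$\|v(t)\|_4\le C(v_0)\quad(1\le t\le T_*),\qquad\|v(t)\|_4^2\le C\kappa^{3/2}t^{-1/4}\quad(t\ge T_*).$$
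The last constant $C$ is absolute.

By Duhamel's formula and the dispersive estimate,
$$\|v(t)\|_4\le\|e^{i(t-1)\Delta}v_0\|_4+C\int_1^t(t-s)^{-3/4}\big(\|v(s)\|_4^3+\|w(s)\|_4^3\big)ds .$$
Take the $L^8$ norm over $[1,T]$. By the Strichartz and Hardy–Littlewood–Sobolev inequalities, the free term, the term containing $w$, and the part of the integral with $s\le T_*$ contribute at most $C(v_0)$. For the remaining part, substitute $s=\theta t$ and use Minkowski's inequality. It contributes at most
$$C\kappa^{3/2}\Big(\int_0^1(1-\theta)^{-3/4}\theta^{-3/8}d\theta\Big)\|v\|_{L^8([1,T];L^4)}.$$
Fix $\kappa$ so that this coefficient is at most $\frac12$. Letting $T\to\infty$, we obtain
$$\|u\|_{L^8([1,\infty);L^4)}\le C(v_0).$$

This bound is independent of $w_0$. For general $w_0$, approximate it in $\dot H^{1/2}$ by radial Schwartz functions of norm less than $\varepsilon_0$. By continuous dependence, the same bound holds on the maximal forward lifespan of $u$. So $u$ is global and scatters forward in time, with finite $L^5_{t,x}$ norm. Time reversal gives the same conclusion backward in time.

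**The uniform bound.** We use a standard consequence of the profile decomposition and the stability theory ([12, 14]; for the radial setting see [7, §3]). A bounded sequence of radial data in $\dot H^{1/2}$ has a subsequence with associated nonlinear profiles $U^j$, which are radial maximal solutions of (1.1), with these properties:

- For some $J$, the profiles with $j>J$ are small global solutions, and $\sum_{j>J}\|U^j\|_{L^5_{t,x}}^5<\infty$.
- If every $U^j$ is global with finite $L^5_{t,x}$ norm, then the solutions along the subsequence are eventually bounded in $L^5_{t,x}$.

We have just proved that every radial solution is global with finite $L^5_{t,x}$ norm. So no bounded sequence of radial data can have $L^5_{t,x}$ norms tending to infinity. This gives the uniform $L^5_{t,x}$ bound, and the Strichartz estimates then give the uniform $L^\infty\dot H^{1/2}$ bound. ∎
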